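\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ade}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\UUU}{\mathcal{U}}
\newcommand{\FFF}{\mathcal{F}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\reg}{\mathrm{reg}}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Log}{Log}

\newtheorem{theorem}{Theorem}[section]
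\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title{Counting compact flats by systole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Spatzier showed in 1983 that in a closed locally symmetric manifold of non-compact type, the total volume of the compact flats with regular systole at most $T$ grows exponentially, at the same rate as the volume of balls in the universal cover. For every irreducible manifold of higher rank we obtain an asymptotic formula for this quantity, with an exponentially small relative error, and we prove that these flats equidistribute. The known asymptotic formulas count a flat once for each of its short regular periods. We show that all but an exponentially small proportion of the flats have just one such period, up to sign. The result also holds for $\SL_n(\ZZ)$, where it extends Sarnak's class number asymptotics to totally real orders of any degree, ordered by their smallest regular unit.
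\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

In negative curvature, closed geodesics are isolated, and the prime geodesic theorem counts them by length. In a locally symmetric manifold of higher rank they come in families. A closed geodesic that is \emph{regular}, in the sense that each of its lifts lies in only one maximal flat, sweeps out a compact flat when it is moved parallel to itself. The natural objects to count are thus the compact flats $\FFF$, and the role of length is played by the \emph{regular systole} $\sys\FFF$, the length of the shortest regular closed geodesic in $\FFF$.

Spatzier \cite{Sp83} determined the exponential growth rate of the total volume of the flats with $\sys\FFF\leq T$. We determine its asymptotics; see \S\ref{sec:def} for definitions, and \S\ref{sec:results} for equidistribution and for the case of $\SL_n(\ZZ)$.

\begin{theorem}\label{thm:flats}
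Let $G$ be a connected linear semisimple Lie group with no compact factors and real rank at least two, let $K$ be a maximal compact subgroup, and let $\Gamma<G$ be an irreducible, torsion-free, cocompact lattice. Write $V(T)$ for the volume of a ball of radius $T$ in $G/K$. Then there are $C_*,u>0$ such that
\[
\sum_{\sys\FFF\leq T}\vol\FFF=\frac{C_*}2\,V(T)\big(1+O(e^{-uT})\big),
\]
where the sum is over the compact maximal flats of $\Gamma\backslash G/K$.
\end{theorem}

Here $C_*$ is the constant in the prime geodesic theorem of Dang and Li (Theorem \ref{thm:DL} below), in which a flat is counted with a multiplicity given by its regular periods of length at most $T$. What is new is the following fact: \emph{outside a family of exponentially small relative volume, a flat with $\sys\FFF\leq T$ has exactly one such period up to sign}.

\subsection{Why a second short period is rare}

Almost all of the volume comes from periods that point close to the direction of maximal entropy in some Weyl chamber. Two such periods in the same chamber differ by a very short period, which is unlikely for reasons of entropy. Two such periods in different chambers need not produce anything shorter. For instance, when $G=\SL_3(\RR)$ they can span a hexagonal lattice, and this happens for the flats coming from the simplest cubic fields \cite{Sh74}. For a product of two hyperbolic surfaces, \emph{every} flat has four shortest regular periods $(\pm l_1,\pm l_2)$. So the proof has to use irreducibility, and we use it through arithmeticity, in three steps.

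\begin{enumerate}[itemsep=.5ex]
\item \emph{Pass to characteristic polynomials}. A period comes from an element $\gamma\in\Gamma$. We bound the total volume of the flats for which the fundamental characters of $\gamma$ take given values, and we gain a factor $1/q$ if $\gamma$ is irregular modulo a squarefree number $q$. See Proposition \ref{prop:mass}.
\item \emph{Write one period in terms of the other}. If $\gamma_1,\gamma_2$ give two periods of the same flat, we expand the eigenvalues of $\gamma_2$ in Steinberg's basis of monomials in the eigenvalues of $\gamma_1$. By the first step the coefficients usually have small denominators. Apart from the constant term they also have small norms, so there are few possibilities for them. See Lemma \ref{lem:few}.
\item \emph{Eliminate the constant term}. For each of these possibilities, either $\gamma_1$ lies on a hypersurface or $\gamma_2$ is a power of $\gamma_1$ up to torsion. See Lemma \ref{lem:eliminate}.
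\end{enumerate}

\subsection{History and related results}

\subsubsection{Counting flats}

In rank one, the formula in Theorem \ref{thm:flats} is a form of the prime geodesic theorem, which goes back to Huber and Selberg for surfaces and to Margulis \cite{Ma69} in variable curvature. In higher rank, Spatzier's growth rate \cite{Sp83} was followed by an equidistribution theorem of Knieper \cite{Kn05}.

The later asymptotic formulas count pairs consisting of a flat and a period. Deitmar \cite{De04} did this for cocompact lattices using the trace formula, and Deitmar, Gon and Spilioti \cite{DGS19} for $\SL_3(\ZZ)$. Guedes Bonthonneau, Guillarmou and Weich \cite{GGW24} obtained a weighted formula for Anosov actions. The closest work to ours is that of Dang and Li \cite{DL22,DL23}, who count periods in a ball and obtain an exponential error term. In \cite[Remark 1.4(7)]{DL22} they expect that the multiplicity can be dropped if one sums over the tori whose smallest period in a fixed chamber is at most $T$. This is the easier, one-chamber part of our result; see Remark \ref{rmk:DL}. For the different problem of ordering flats by discriminant, see \cite{ELMV09}.

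\subsubsection{Class numbers}

Sarnak \cite{Sa82} used the prime geodesic theorem for $\SL_2(\ZZ)$ to average the class numbers of real quadratic orders, ordered by their fundamental unit. The versions in higher degree in \cite{De04,DGS19} sum over pairs consisting of an order and a unit. In Corollary \ref{cor:class} each order appears once, as it does for Sarnak.

\subsubsection{Reliance on the literature}

The main term is taken from \cite{DL22,DL23}. Besides classical results on arithmetic groups and algebraic numbers, we use the theorems of Steinberg \cite{St65,St75}, Aizenbud--Avni \cite{AA16}, Cluckers--Glazer--Hendel \cite{CGH23} and Gorodnik--Nevo \cite{GN12} that are stated in \S\ref{sec:def}. Two ideas are also borrowed. Writing the volume attached to a characteristic polynomial as a product of local densities of the Steinberg map is the point of view of Frenkel, Langlands and Ng\^o \cite{FLN10}. The proof of Lemma \ref{lem:integral} follows the description of regular centralizers by Donagi and Gaitsgory \cite{DG02}.

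\subsection{Other lattices}

Among non-uniform lattices we treat only the finite index subgroups of $\SL_n(\ZZ)$, which are the ones covered by \cite{DL22}. Apart from the main term, cocompactness matters chiefly in Lemma \ref{lem:good}(a), where we discard the periods whose holonomy is singular. There are no such periods for $\SL_n(\ZZ)$.

\subsection*{Outline of the paper}

Section \ref{sec:def} sets up periodic tori and the arithmetic model of $\Gamma$, and collects the results we quote. The theorems are stated in \S\ref{sec:results} and proved in \S\ref{sec:pf}.

\section{Background definitions}\label{sec:def}

Throughout the paper, either $G$ and $\Gamma$ are as in Theorem \ref{thm:flats}, or $G=\SL_n(\RR)$ with $n\geq3$ and $\Gamma$ has finite index in $\SL_n(\ZZ)$. The letters $C$ and $c$ denote positive constants that may change from line to line. They depend only on $G$, $\Gamma$, and any subscripts.

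\subsection{Periodic tori}

Let $A=\exp\fa$ be a maximal connected split torus compatible with $K$, let $M$ be its centralizer in $K$, and let $W_\fa$ be its Weyl group. We use the Killing norm on $\fa$ and the corresponding metric on $G/K$. Fix a closed chamber $\fa^+$. For $Y\in\fa$, let $Y^+$ be the point of $W_\fa Y$ in $\fa^+$, and call $Y$ \emph{regular} if $Y^+$ is in the interior of $\fa^+$.

Let $\rho$ be half the sum of the positive roots, with multiplicity. Put $\delta=2\|\rho\|$, and let $Y_0$ be the unit vector with $2\rho(Y_0)=\delta$. Then $(-Y_0)^+=Y_0$, and $V(T)$ is asymptotic to a constant times $T^{(\dim\fa-1)/2}e^{\delta T}$. Expanding the square shows that
\begin{equation}\label{eqn:direction}
2\rho(Y^+)\leq\delta T-\frac{\delta}{2T}\|Y^+-TY_0\|^2\quad\text{whenever }\|Y\|\leq T.
\end{equation}

\begin{definition}[Tori and periods]
A \emph{periodic torus} is a compact orbit $F$ of $A$ in $\Gamma\backslash G/M$. Its \emph{periods} are the $Y\in\fa$ for which $e^Y$ acts trivially on $F$. They form a lattice $\Lambda(F)$, and $F\cong\fa/\Lambda(F)$ carries Lebesgue measure. We write $\sys F$ for the least norm of a regular period, $N_T(F)$ for the number of regular periods of norm at most $T$, and $N_T^+(F)$ for the number of these that lie in $\fa^+$.
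\end{definition}

A \emph{compact flat} is a $\Gamma$-orbit of maximal flats in $G/K$ with cocompact stabilizers, and its volume is that of the quotient by the stabilizer. The group $W_\fa$ acts on $\Gamma\backslash G/M$ on the right, and compact flats $\FFF$ correspond to $W_\fa$-orbits of periodic tori $F$. Suppose $\Gamma$ is torsion-free, and let $h$ be the order of the linear holonomy group of $\FFF$. Then the orbit consists of $|W_\fa|/h$ tori of volume $h\vol\FFF$. An element with non-trivial linear part has a singular axis. Thus
\begin{equation}\label{eqn:flat-torus}
\sum_{F\text{ over }\FFF}\vol F=|W_\fa|\vol\FFF\qquad\text{and}\qquad\sys F=\sys\FFF.
\end{equation}

Let $\mu$ be the Haar probability measure on $\Gamma\backslash G/M$. We write $\|\ph\|_{\mathrm{Lip}}$ for the sum of the supremum norm and the Lipschitz constant.

\begin{theorem}[{\cite[Theorem 1.3]{DL23}, \cite[Theorem 1.3]{DL22}}]\label{thm:DL}
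There are $C_*,u>0$ such that every bounded Lipschitz function $\ph$ on $\Gamma\backslash G/M$ satisfies
\[
\frac1{V(T)}\sum_FN_T^+(F)\int_F\ph=C_*\int\ph\,d\mu+O\big(e^{-uT}\|\ph\|_{\mathrm{Lip}}\big).
\]
\end{theorem}

\subsection{The arithmetic model}

By the arithmeticity theorem \cite[Chapter IX]{Ma91} and Borel's description of commensurators \cite{Bo66}, there is a simply connected, almost $\QQ$-simple group $\bG$ with the following properties. The group $\bG^\ad(\RR)^\circ$ is the product of $G/Z(G)$ and a compact group, and the image of $\Gamma$ in $G/Z(G)$ is the isomorphic projection of an arithmetic subgroup of $\bG^\ad(\QQ)$. The Galois group permutes the absolutely simple factors of $\bG^\ad$ transitively, so $\bG^\ad(\QQ)$ projects injectively to each of them.

Let $Z$ be the center of $\bG$, and let $\tG\subset\bG(\overline\QQ)$ be the full preimage of this arithmetic subgroup. Then $\Gamma_0=\tG\cap\bG(\QQ)$ is arithmetic, and it is normal of finite index in $\tG$. The Galois conjugates of any $\gamma\in\tG$ lie in $Z\gamma$. We fix a Galois number field $E\subset\CC$ that splits $\bG$ and satisfies $\tG\subset\bG(E)$. The matrix entries of elements of $\tG$ have bounded denominators.

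\begin{definition}[The element of a period]\label{def:element}
For each periodic torus $F$, fix $g\in G$ with $\Gamma gM\in F$. For each $Y\in\Lambda(F)$, choose an element of $\Gamma\cap ge^YMg^{-1}$, and let $\gamma(F,Y)$ be a lift of it to $\tG$.
\end{definition}

The elements of $\Gamma$ chosen for a given $F$ commute. Indeed, their commutators lie in the finite group $\Gamma\cap gMg^{-1}$, which is trivial when $\Gamma$ is torsion-free, while for $\SL_n(\RR)$ the group $MA$ is abelian. The adjoint eigenvalues of elements of $\tG$ are algebraic integers of bounded degree, so non-zero periods are bounded away from $0$. Hence
\begin{equation}\label{eqn:multiplicity}
N_T(F)\leq CT^{\dim\fa}\quad\text{for all }F\text{ and all }T\geq1.
\end{equation}

\subsection{The Steinberg map}\label{sec:steinberg}

Let $r$ be the absolute rank of $\bG$ and $W$ its absolute Weyl group. Let $\omega_1,\dots,\omega_r$ be the fundamental weights and $\chi_1,\dots,\chi_r$ the characters of the fundamental representations. We choose the positive roots compatibly with $\fa^+$ and regard weights also as linear forms on $\fa$. Thus $\omega_j\geq0$ on $\fa^+$ and $\sum_j\omega_j=\rho$. A Galois automorphism $\tau$ acts on the weights through a diagram automorphism. We write $\bar\nu$ for the average of the Galois orbit of a weight $\nu$. A fundamental weight of a simple factor is positive on every non-zero dominant vector of that factor, so
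\begin{equation}\label{eqn:positive}
c_0:=\min_j\bar\omega_j(Y_0)>0.
\end{equation}

Given a maximal torus $\bT$ and a Borel subgroup containing it, a weight $\nu$ defines a character $e^\nu\colon t\mapsto t^\nu$ of $\bT$. If $\gamma=\gamma(F,Y)$ lies in $\bT$ and $\nu$ is dominant, then
\begin{equation}\label{eqn:size}
\max_{w\in W}|\gamma^{w\nu}|=e^{\nu(Y^+)}.
\end{equation}
Let $\Delta=\prod_{\alpha>0}(e^{\alpha/2}-e^{-\alpha/2})$ be the Weyl denominator.

An element of $\bG$ is \emph{regular} if its centralizer has dimension $r$, or equivalently if it lies in only finitely many Borel subgroups. By \cite{St65}, the \emph{Steinberg map} $(\chi_1,\dots,\chi_r)\colon\bG\to\bT/W$ is flat with reduced fibers, and it is smooth exactly on the set $\bG^\reg$ of regular elements. Where $\Delta^2\neq0$, each fiber is a single class of regular semisimple elements, whose centralizers are tori. In general a fiber is a homogeneous bundle whose fiber is the unipotent variety of a reductive group, so it has rational singularities \cite{He76}.

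\begin{theorem}[\cite{St75}]\label{thm:basis}
For $v\in W$, let $\lambda_v$ be the sum of the $\omega_j$ whose simple root is made negative by $v^{-1}$, and let $\nu_v=v^{-1}\lambda_v$. Then the characters $e^{\nu_v}$ form a basis of $\CC[\bT]$ over $\CC[\bT]^W$, and
\[
\det\big(e^{w\nu_v}\big)_{w,v\in W}=\pm\Delta^{|W|/2}.
\]
\end{theorem}

Note that $\lambda_v=0$ only for $v=1$, and that $\sum_v\lambda_v=\frac12|W|\rho$.

\begin{definition}[Integer coordinates]\label{def:coordinates}
Fix one of the finitely many cosets $\gamma_*\Gamma_0\subset\tG$. Let $\bX=\gamma_*\bG$, with the $\QQ$-structure for which $x\mapsto\gamma_*x$ is defined over $\QQ$. The action of $\bG$ on $\bX$ by conjugation is defined over $\QQ$. The Galois group permutes the functions $\chi_j$ on $\bX$ up to roots of unity, so their span has a rational basis. After scaling, this basis gives a $\QQ$-morphism $\chi$ from $\bX$ to affine $r$-space with $\chi(\gamma_*\Gamma_0)\subset\ZZ^r$, and
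\[
\chi_j=\ell_j\circ\chi
\]
for linear forms $\ell_j$ over $E$ that are permuted in the same way. A constant multiple of $\Delta^2$ equals $D\circ\chi$ for a polynomial $D$ with integer coefficients.

Let $f_1,\dots,f_s$ be the $r\times r$ minors of $d\chi$ in a rational basis of invariant vector fields, scaled to take integer values on $\gamma_*\Gamma_0$. The \emph{index} of a regular element $\gamma\in\gamma_*\Gamma_0$ is
\[
m(\gamma)=\gcd\big(f_1(\gamma),\dots,f_s(\gamma)\big).
\]
\end{definition}

Since $\Delta^2$ vanishes wherever all the $f_i$ do, the Nullstellensatz gives an integer $C_1$ with
\begin{equation}\label{eqn:divides}
m(\gamma)\mid C_1D(\chi(\gamma))^{C_1}.
\end{equation}
All our estimates are made one coset at a time, and we leave the coset out of the notation.

\subsection{Two counting theorems}

Since $\chi$ is flat and its fibers are reduced with rational singularities, the next theorem applies to it. We fix an integral model of $\chi$.

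\begin{theorem}[{\cite[Theorem 3.4]{AA16}, \cite[Theorem A]{CGH23}}]\label{thm:FRS}
For every prime $p$, the image under $\chi$ of a smooth compactly supported measure on $\bX(\QQ_p)$ has a continuous density. Moreover, for all large primes $p$, all $k\geq1$ and all $a\in(\ZZ/p^k)^r$, the equation $\chi(x)=a$ has at most $Cp^{k(\dim\bX-r)}$ solutions in $\bX(\ZZ/p^k)$. At most $Cp^{k(\dim\bX-r)-1}$ of them reduce modulo $p$ to a point where $\chi$ is not smooth.
\end{theorem}

\begin{theorem}[\cite{GN12}]\label{thm:GN}
Fix a $\QQ$-embedding $\bG\subset\GL_d$ and a proper closed subvariety of $\bG$. There is $\kappa>0$ such that if $\bG(\ZZ)$ has $N$ elements of norm at most $R$, then $O(N^{1-\kappa})$ of them lie on the subvariety.
\end{theorem}

\section{Main results}\label{sec:results}

\subsection{Uniqueness of the short period}

Periods come in pairs $\pm Y$, so $\sys F\leq T$ exactly when $N_T(F)\geq2$. Our main estimate says that equality is the rule.

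\begin{theorem}\label{thm:unique}
There is $u>0$ such that
\[
\sum_{F\,:\,N_T(F)>2}N_T(F)\vol F=O\big(e^{(\delta-u)T}\big).
\]
\end{theorem}

The proof rests on the following bound. Here and below, a \emph{pair} $(F,Y)$ consists of a periodic torus and a regular period of it.

\begin{proposition}\label{prop:mass}
Let $a\in\ZZ^r$ satisfy $D(a)\neq0$, and let $q\geq1$ be squarefree. Then for every $\eps>0$,
\[
\sum\vol F\leq C_\eps\,\frac{|D(a)|^{1/2+\eps}}q,
\]
where the sum is over the pairs $(F,Y)$ for which $\gamma=\gamma(F,Y)$ satisfies $\chi(\gamma)=a$ and $q\mid m(\gamma)$.
\end{proposition}

The constant $C_\eps$ comes from the Brauer--Siegel theorem and is not effective.

\subsection{Counting and equidistribution}

\begin{theorem}\label{thm:equi}
There is $u>0$ such that every bounded Lipschitz function $\ph$ on $\Gamma\backslash G/M$ satisfies
\[
\frac1{V(T)}\sum_{\sys F\leq T}\int_F\ph=\frac{|W_\fa|\,C_*}2\int\ph\,d\mu+O\big(e^{-uT}\|\ph\|_{\mathrm{Lip}}\big).
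\]
\end{theorem}

Theorem \ref{thm:flats} is the case $\ph=1$, by \eqref{eqn:flat-torus}.

\begin{remark}\label{rmk:DL}
If $N_T^+(F)>1$ then $N_T(F)>2$. So by Theorem \ref{thm:unique}, Theorem \ref{thm:DL} remains true with $\min(N_T^+(F),1)$ in place of $N_T^+(F)$, as expected in \cite{DL22}.
\end{remark}

\subsection{Class numbers}

Let $\OOO$ be an order in a totally real field of degree $n$. Write $R(\OOO)$ for its regulator, and $h(\OOO)$ for the number of homothety classes of lattices in the field whose multiplier ring is exactly $\OOO$. For a unit $\theta$, let $\Log\theta\in\RR^n$ list the logarithms of the absolute values of its conjugates. Let $l(\OOO)$ be the least Euclidean norm of $\Log\theta$, taken over the units of norm one for which these $n$ numbers are distinct.

\begin{corollary}\label{cor:class}
For every $n\geq3$ there is $c_n>0$ such that
\[
\sum_{l(\OOO)\leq T}\frac{h(\OOO)R(\OOO)}{|\Aut\OOO|}\sim c_nT^{(n-2)/2}\exp\Big(T\sqrt{n(n^2-1)/3}\Big),
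\]
where the sum is over isomorphism classes of totally real orders of degree $n$.
\end{corollary}

\section{Proofs}\label{sec:pf}

\subsection{Volume in a fiber: proof of Proposition \ref{prop:mass}}

We may assume that the sum is not empty. The fiber $\bX_a=\chi^{-1}(a)$ is a single geometric orbit. The centralizers of its rational points are therefore canonically isomorphic to one $\QQ$-torus $\bT$. This torus is anisotropic: in the cocompact case $\bG$ itself is anisotropic, and for $\SL_n(\ZZ)$ this follows from the compactness of $F$. Let $L(s,\bT)=\prod_pL_p(s)$ be the Artin $L$-function of its character group.

\subsubsection{Measures}

Fix a rational invariant volume form $\Omega$ on $\bG$, and transport it to $\bX$. The quotient $\Omega_a=\Omega/\chi^*(da_1\wedge\dots\wedge da_r)$ is a rational invariant volume form on $\bX_a\cong\bT\backslash\bG$. So $\Omega_a=\Omega/\Omega_\bT$ for a rational invariant form $\Omega_\bT$ on $\bT$.

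Let $\Omega_0=\bigwedge_jde^{\omega_j}/e^{\omega_j}$. The Jacobian in Weyl's integration formula is $\pm\Delta^2$, and $\bigwedge_jd\chi_j=\pm\Delta\,\Omega_0$ on $\bT$. Hence on $\bT(\RR)$ we have
\begin{equation}\label{eqn:forms}
|\Omega_0|=c\,|D(a)|^{1/2}|\Omega_\bT|.
\end{equation}

Choose a compact open subgroup $\KKK=\prod_p\KKK_p$ of $\bG(\Ade_f)$ containing $\Gamma_0$, and put $\Gamma_1=\bG(\QQ)\cap\KKK$. Choose a compact open $\KKK$-invariant set $\prod_p\UUU_p\subset\bX(\Ade_f)$ containing $\gamma_*\Gamma_0$. Outside a fixed finite set $S$ of primes, $\bG$ has good reduction, $\KKK_p=\bG(\ZZ_p)$, $\UUU_p=\bX(\ZZ_p)$, and $p\mid m(\gamma)$ exactly when $\chi$ fails to be smooth at $\gamma$ modulo $p$. For each $p\notin S$ dividing $q$, shrink $\UUU_p$ to the set of points with non-smooth reduction. Let $\UUU$ be the resulting product.

\subsubsection{From tori to adeles}

Let $\gamma=\gamma(F,Y)$ with $Y$ regular. It translates a unique maximal flat, so at most $|W_\fa|$ pairs give the same $\Gamma_0$-conjugacy class. Its centralizer $\bT_\gamma(\RR)$ maps onto $\fa$ with compact kernel, and $\Gamma_0\cap\bT_\gamma$ maps into $\Lambda(F)$. There are finitely many conjugacy classes of real maximal tori, and the finite subgroups of $\Gamma_0$ have bounded order. Thus $\vol F$ is at most $C$ times the $|\Omega_0|$-volume of $(\Gamma_0\cap\bT_\gamma)\backslash\bT_\gamma(\RR)$. Since $[\Gamma_1:\Gamma_0]<\infty$, \eqref{eqn:forms} bounds the sum in the proposition by $C|D(a)|^{1/2}\Sigma$, where
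\[
\Sigma=\sum_{\gamma\in(\bX_a(\QQ)\cap\UUU)/\Gamma_1}|\Omega_\bT|\big((\Gamma_1\cap\bT_\gamma)\backslash\bT_\gamma(\RR)\big).
\]

Fix $\gamma\in\bX_a(\QQ)$ and consider the space
\[
\bT_\gamma(\QQ)\backslash\big(\bT_\gamma(\RR)\times\{g\in\bG(\Ade_f):g^{-1}\gamma g\in\UUU\}\big).
\]
Decompose it into double cosets $\bT_\gamma(\QQ)g\KKK$ and keep those with $g$ rational. This shows that its volume is at least $\vol\KKK$ times the part of $\Sigma$ that comes from the $\bG(\QQ)$-orbit of $\gamma$.

On the other hand, give $\bT(\Ade)$ the measure $|\Omega_\bT|_\infty\prod_pL_p(1)|\Omega_\bT|_p$. Then $\bT(\QQ)\backslash\bT(\Ade)$ has volume $\mathrm{Tam}(\bT)L(1,\bT)$, where $\mathrm{Tam}$ is the Tamagawa number. The volume of our space is this number times the measure of the part of the $\bG(\Ade_f)$-orbit of $\gamma$ that lies in $\UUU$, taken with respect to $\prod_pL_p(1)^{-1}|\Omega_a|_p$.

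The number of $\bG(\QQ)$-orbits in one $\bG(\Ade_f)$-orbit is at most the order of the kernel of $H^1(\QQ,\bT)\to\prod_pH^1(\QQ_p,\bT)$. This is at most $2^r$ times the order of the Tate--Shafarevich group. By Ono's formula \cite{On63}, the product of the latter order with $\mathrm{Tam}(\bT)$ is the order of the first Galois cohomology of the character group, which is bounded in terms of $r$. Summing over the orbits gives
\begin{equation}\label{eqn:product}
\Sigma\leq C\,L(1,\bT)\prod_p\frac{|\Omega_a|_p\big(\bX_a(\QQ_p)\cap\UUU_p\big)}{L_p(1)\,|\Omega|_p(\KKK_p)}.
\end{equation}

\subsubsection{Local densities}

Suppose $p\notin S$ and $p\nmid D(a)$. Then $\chi$ is smooth along $\bX_a$ modulo $p$, so $p\nmid q$, and $\bT$ has good reduction. By Lang's theorem $|\bX_a(\FF_p)|=|\bG(\FF_p)|/|\bT(\FF_p)|$, and $|\bT(\FF_p)|=p^rL_p(1)^{-1}$. So the factor at $p$ in \eqref{eqn:product} equals $1$.

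At the other primes the denominator is bounded below. The numerator is the density at the regular value $a$ of the image under $\chi$ of the measure $|\Omega|_p$ on $\UUU_p$. After enlarging $S$ once and for all, Theorem \ref{thm:FRS} bounds it by $C$, and by $C/p$ when $p\notin S$ divides $q$. The product in \eqref{eqn:product} is thus at most $C_\eps|D(a)|^\eps/q$.

Finally, the splitting field of $\bT$ has bounded degree and is ramified only at $S$ and at the primes dividing $D(a)$. So its discriminant is at most $C|D(a)|^C$. By Artin's induction theorem, a bounded power of $L(s,\bT)$ is a product of boundedly many Dedekind zeta functions of subfields and their inverses. The Brauer--Siegel theorem then gives $L(1,\bT)\leq C_\eps|D(a)|^\eps$, and the proposition follows. \qed

\subsection{Lattice points in boxes}

For $Y\in\fa^+$, define
\[
B(Y)=\{a\in\RR^r:|\ell_j(a)|\leq C_2e^{\omega_j(Y)}\text{ for all }j\}.
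\]
We take $C_2$ larger than the dimensions of the fundamental representations. By \eqref{eqn:size}, we can also take it so large that $\chi(\gamma(F,Y'))\in B(Y)$ whenever $\|(Y')^+-Y\|\leq1$. Weights exchanged by complex conjugation agree on $\fa$, so multiplying each $\ell_j$ by $e^{\omega_j(Y)}$ is a real linear map. It takes $B(0)$ to $B(Y)$, and therefore $\vol B(Y)=e^{\rho(Y)}\vol B(0)$.

\begin{lemma}\label{lem:box}
We have $|B(Y)\cap\ZZ^r|\leq Ce^{\rho(Y)}$ for all $Y\in\fa^+$. If $B$ is a dilate of $B(TY_0)$ by a factor of at least $1$, then the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $P\neq0$ is a complex polynomial of degree at most $d$ and $\eps\geq0$, then at most $C_d(\eps+e^{-c_0T})^{1/d}\vol B$ points $a\in B\cap\ZZ^r$ satisfy $|P(a)|\leq\eps\sup_B|P|$.
\item If $1\leq k\leq e^{c_0T}$, then at most $Ck^{-c}\vol B$ points $a\in B\cap\ZZ^r$ satisfy $k\mid D(a)$.
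\end{enumerate}
\end{lemma}

\begin{proof}
Write a non-zero integral linear form as $\sum_jx_j\ell_j$. The $x_j\in E$ have bounded denominators and are permuted by the Galois group up to roots of unity. So the product of the $|x_j|$ over some Galois orbit is at least $c$. It follows that the supremum of the form on $B(Y)$ is at least
\[
c\max_j|x_j|e^{\omega_j(Y)}\geq c\exp\big(\min_j\bar\omega_j(Y)\big).
\]
By Minkowski reduction and Mahler's transference theorem \cite[Chapter VIII]{Ca59}, there is a basis of $\ZZ^r$ in which $B(Y)$ lies between $c\Pi$ and $\Pi$, where $\Pi$ is a centered coordinate box whose sides are all at least $c\exp(\min_j\bar\omega_j(Y))$. This gives the first claim. For $B$, the sides are at least $ce^{c_0T}$ by \eqref{eqn:positive}.

For (i), rescale $\Pi$ to the unit cube. The lattice becomes a grid of mesh at most $Ce^{-c_0T}$. All norms on polynomials of degree at most $d$ are equivalent, so $|P|\leq C_d(\eps+e^{-c_0T})\sup_\Pi|P|$ on the grid cell of each point to be counted. Now apply Remez's inequality \cite{BG73}: the part of a cube where $|P|$ is at most $t$ times its supremum has relative volume at most $C_dt^{1/d}$.

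For (ii), each residue class modulo $k$ contains at most $Ck^{-r}\vol B$ points of $B$, so it is enough to bound the density of zeros of $D$ modulo $k$. After a fixed unimodular substitution, $D$ has degree $d=\deg D$ in the first variable, with constant leading coefficient. Fix the other variables. If $p^j\mid D(a)$, then the first variable is within $p$-adic distance $Cp^{-j/d}$ of one of $d$ roots. The density modulo $p^j$ is thus at most $Cp^{-j/d}$, and the density modulo $k$ is at most $Ck^{-1/(2d)}$.
\end{proof}

\subsection{Most periods are good}

From now on $T$ is large, and all pairs $(F,Y)$ have $\|Y\|\leq T$. A family of pairs, depending on $T$, is \emph{negligible} if the sum of $\vol F$ over it is $O(e^{(\delta-u)T})$ for some $u>0$. By \eqref{eqn:size}, the element $\gamma$ of any pair has $|D(\chi(\gamma))|\leq Ce^{\delta T}$. So Proposition \ref{prop:mass} with $q=1$ gives the following.

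\begin{lemma}\label{lem:negligible}
A family of pairs with $D\neq0$ is negligible if, for some $u>0$, the map $(F,Y)\mapsto\chi(\gamma(F,Y))$ takes $O(e^{(\delta/2-u)T})$ values on it.
\end{lemma}

Call a semisimple element $t$ \emph{generic} if $t^{|Z|(\nu-\nu')}\neq1$ whenever $\nu\neq\nu'$ lie in the same orbit $W\omega_j$. The non-generic classes are the zeros of a fixed non-zero polynomial in the $\chi_j$. If $t$ is generic and $wt\in Zt$, then $w$ fixes every $\omega_j$, so $w=1$. Hence the centralizer in $\bG^\ad$ of the image of a generic element is a maximal torus.

\begin{lemma}\label{lem:good}
For every sufficiently small $\sigma>0$ there is $\eta\in(0,\sigma]$ such that, outside a negligible family of pairs, $\gamma=\gamma(F,Y)$ has the following properties:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $D(\chi(\gamma))\neq0$;
\item $\|Y^+-TY_0\|\leq\eta T$;
\item $\gamma$ is generic and $|\Delta(\gamma)|\geq e^{(\delta/2-\sigma)T}$;
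\item $m(\gamma)\leq e^{\sigma T}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $\SL_n(\ZZ)$ this is automatic, so let $\Gamma$ be cocompact and fix a bounded fundamental domain in $G/M$. The volume of $F$ is at most $C$ times the number of its lifts that meet this domain. Each such lift is translated by $Y$ under a conjugate of $\gamma$. This conjugate moves the base point of $G/K$ by at most $T+C$, and it determines the lift up to $W_\fa$. So it suffices to count the elements of $\tG$ with displacement at most $T+C$ that lie on the hypersurface $\Delta^2=0$.

Embed $\bG$ in $\GL_d$ using the exterior algebra of its Lie algebra, together with a rational form of a multiple of the sum of the fundamental representations. An element with Cartan projection $Y'$ then has norm comparable to $e^{2\rho(Y')}$. The elements to be counted have norm at most $Ce^{\delta T}$. By comparison with Haar measure, $\bG(\ZZ)$ has at most $CT^{\dim\fa}e^{\delta T}$ elements of this size. Since $\tG$ is covered by finitely many translates of $\bG(\ZZ)$, Theorem \ref{thm:GN} gives the claim.

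(b) Cover the set of $Y^+$ that violate (b) by $CT^{\dim\fa}$ unit balls centered in it. By \eqref{eqn:direction} and Lemma \ref{lem:box}, each ball accounts for at most $C\exp(\frac12\delta T(1-\eta^2/2))$ values of $\chi(\gamma)$. So Lemma \ref{lem:negligible} applies, for any $\eta>0$.

For the remaining pairs, $\chi(\gamma)$ lies in $B=e^{C\eta T}B(TY_0)$, and
\[
\vol B\leq Ce^{(\delta/2+C\eta)T}.
\]
In each case below we save an exponential factor whose rate depends on $\sigma$ but not on $\eta$. We then choose $\eta$ small compared with these rates.

(c) Genericity follows from Lemma \ref{lem:box}(i) with $\eps=0$. The monomial $e^\rho$ has coefficient $1$ in $\Delta$. By Cauchy's inequality, $|\Delta(t)|\geq e^{\delta T/2}$ for some $t\in\bT(\CC)$ with $|t^\nu|=e^{T\nu(Y_0)}$ for all $\nu$. The point $\chi(t)$ satisfies the inequalities that define $B(TY_0)$, although it may not be real. After rescaling to $B(0)$, the suprema of a polynomial of given degree over the real box and over the complex box are equivalent norms. Hence $\sup_B|D|\geq ce^{\delta T}$. Now apply Lemma \ref{lem:box}(i) with $P=D$ and $\eps=Ce^{-2\sigma T}$.

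(d) Write $\rad k$ for the product of the primes dividing $k$, and let $\sigma'>0$ be small compared with $\sigma$. Consider first the pairs with $q=\rad m(\gamma)>e^{\sigma'T}$. For a given $a=\chi(\gamma)$, \eqref{eqn:divides} leaves at most $C_\eps e^{\eps T}$ choices of $q$. By Proposition \ref{prop:mass}, these pairs contribute at most $C_\eps e^{(\delta/2-\sigma'+\eps)T}\vol B$, which is negligible.

Now suppose that $m(\gamma)>e^{\sigma T}$ and $\rad m(\gamma)\leq e^{\sigma'T}$. Put $\sigma_1=\sigma/(2C_1)$. By \eqref{eqn:divides}, the part of $D(a)$ supported on the primes of $m(\gamma)$ exceeds $e^{\sigma_1T}$. Removing one prime factor at a time, we find a divisor $k$ of $D(a)$ with
\[
e^{\sigma_1T}\leq k\leq e^{(\sigma_1+\sigma')T}\leq e^{c_0T}\qquad\text{and}\qquad\rad k\leq e^{\sigma'T}.
\]
There are at most $C_\eps e^{(\sigma'+\eps)T}$ such integers, because the Euler product for $\sum_kk^{-\eps}/\rad k$ converges for every $\eps>0$. By Lemma \ref{lem:box}(ii), at most $C_\eps e^{(\sigma'+\eps-c\sigma_1)T}\vol B$ values of $a$ occur. Taking $\sigma'<c\sigma_1/2$, we conclude by Lemma \ref{lem:negligible}.
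\end{proof}

We call a period \emph{good} if its pair satisfies (a)--(d).

\subsection{Two good periods on one torus}

Let $Y_1,Y_2$ be good periods of the same torus $F$, and put $\gamma_i=\gamma(F,Y_i)$. The images of $\gamma_1,\gamma_2$ in $\bG^\ad$ commute and $\gamma_1$ is generic, so $\gamma_2$ lies in the maximal torus $\bT$ containing $\gamma_1$. We write $x\lesssim y$ if $x\leq Ce^{C\sigma T}y$, with $C$ independent of $\sigma$.

Fix a fundamental weight $\lambda$ with $\bar\lambda(Y_0)=c_0$. Given $t,z\in\bT$ with $t$ regular, Theorem \ref{thm:basis} shows that there are unique numbers $b_v=b_v(t,z)$ such that
\begin{equation}\label{eqn:expand}
z^{w\lambda}=\sum_{v\in W}b_v\,t^{w\nu_v}\qquad\text{for all }w\in W.
\end{equation}
They do not depend on the choice of Borel subgroup containing $\bT$.

\subsubsection{The coefficients}

\begin{lemma}\label{lem:integral}
After enlarging $E$ once and for all, there is an integer $C_3$ such that $C_3m(t)^{C_3}b_v(t,z)$ is an algebraic integer in $E$ whenever $t,z\in\tG$ commute and $t$ is regular semisimple.
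\end{lemma}

\begin{proof}
We work over $\overline\QQ$. Let $\bar J$ be the closure in $\bG\times\bG$ of the set of commuting $(t,z)$ with $t$ regular semisimple. Let $J\subset\bar J$ be the open set where $t$ is regular. We claim that $b_v$ extends to a regular function on $J$.

Consider the variety of couples $(t,\mathbf{B})$ with $t\in\bG^\reg$ and $\mathbf{B}$ a Borel subgroup containing $t$. Its natural map to $\bG^\reg\times_{\bT/W}\bT$ is proper, birational and quasi-finite. The target is smooth, since the Steinberg map is smooth on $\bG^\reg$. So this map is an isomorphism. Thus each point of $J'=J\times_{\bT/W}\bT$ comes with a Borel subgroup $\mathbf{B}$ containing $t$.

The scheme $J'$ is finite, flat and generically \'etale over $J$, so it is reduced. On the dense open set where $t$ is semisimple we have $z\in\mathbf{B}$, and hence this holds everywhere. Evaluating $\lambda$ on the image of $z$ in $\mathbf{B}/[\mathbf{B},\mathbf{B}]$ gives a regular function on $J'$. By Theorem \ref{thm:basis}, it is a linear combination of the $e^{\nu_v}$ with coefficients that are regular on $J$. These coefficients extend the $b_v$, which proves the claim.

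The set $\bar J\setminus J$ is the common zero set of the $f_i(t)$, and $\bar J$ is affine. So for some $N$, each $f_i(t)^Nb_v$ is the restriction of a polynomial in the entries of $t$ and $z$. Enlarge $E$ to contain the coefficients of these polynomials. Their values on $\tG\times\tG$ lie in $E$ and have bounded denominators. Since $m(t)^N$ is an integer combination of the $f_i(t)^N$, the lemma follows.
\end{proof}

For $\Phi\in\CC[\bT]$ and $w\in W$, write $\Phi^w$ for the result of replacing each $e^\nu$ by $e^{w\nu}$.

\begin{lemma}\label{lem:few}
There is a set $\mathcal{P}_T$ of linear combinations of the $e^{\nu_v}$, with $|\mathcal{P}_T|\lesssim1$, that has the following property. For any two good periods of one torus, there are $\Phi,\Psi\in\mathcal{P}_T$ and $b,b'\in\CC$ such that
\begin{equation}\label{eqn:two}
\gamma_2^{w\lambda}=b+\Phi^w(\gamma_1)\quad\text{and}\quad\gamma_2^{-w\lambda}=b'+\Psi^w(\gamma_1)\quad\text{for all }w\in W.
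\end{equation}
\end{lemma}

\begin{proof}
Apply Cramer's rule to \eqref{eqn:expand} with $(t,z)=(\gamma_1,\gamma_2)$. By \eqref{eqn:size} and (b), the entries of the column indexed by $v$ are $\lesssim e^{T\lambda_v(Y_0)}$, and the left-hand sides are $\lesssim e^{T\lambda(Y_0)}$. By (c),
\[
\prod_ve^{T\lambda_v(Y_0)}=e^{|W|\delta T/4}\lesssim|\Delta(\gamma_1)|^{|W|/2},
\]
and the last quantity is the absolute value of the determinant. Therefore $|b_v|\lesssim\exp(T(\lambda-\lambda_v)(Y_0))$.

A Galois automorphism $\tau$ turns \eqref{eqn:expand} into a system of the same kind, in which each $\gamma_i$ is multiplied by a central element and each weight is replaced by its image under $\tau$. Since $\tau\rho=\rho$, the same estimate gives
\begin{equation}\label{eqn:conjugates}
|\tau b_v|\lesssim\exp\big(T(\tau\lambda-\tau\lambda_v)(Y_0)\big).
\end{equation}
If $v\neq1$, then $\lambda_v$ is a non-empty sum of fundamental weights, so $\bar\lambda_v(Y_0)\geq c_0=\bar\lambda(Y_0)$. The product of the right-hand sides of \eqref{eqn:conjugates} over $\tau\in\mathrm{Gal}(E/\QQ)$ is then at most $1$.

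The number of integers $x\in E$ with $|\tau x|\leq R_\tau$ for all $\tau$ is at most $C(1+\prod_\tau R_\tau)$. Indeed, this region can be cut into that many pieces in each of which all differences have norm less than $1$ in absolute value. By Lemma \ref{lem:integral} and (d), $b_v$ has a denominator $\lesssim1$. So for $v\neq1$ it lies in a set of cardinality $\lesssim1$ that does not depend on $F$.

We take $\Phi=\sum_{v\neq1}b_ve^{\nu_v}$ and $b=b_1$. Since $(-Y_0)^+=Y_0$, the same bounds hold with $\gamma_2^{-1}$ in place of $\gamma_2$, and this gives $\Psi$ and $b'$.
\end{proof}

\subsubsection{Eliminating the constant terms}

The numbers $b$ and $b'$ can be exponentially large, so we cannot list their possible values. Instead we solve for them.

\begin{lemma}\label{lem:eliminate}
Suppose $|W\lambda|\geq3$, and let $\Phi,\Psi$ be linear combinations of the $e^{\nu_v}$. There is a non-zero polynomial $P\in\CC[\bT]^W=\CC[\chi_1,\dots,\chi_r]$, of degree bounded independently of $\Phi$ and $\Psi$, with the following property. If \eqref{eqn:two} holds and $P(\gamma_1)\neq0$, then there are $j\in\ZZ$ and a root of unity $\zeta$ such that
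\begin{equation}\label{eqn:power}
\gamma_2^{w\lambda}=\zeta\,\gamma_1^{jw\lambda}\qquad\text{for all }w\in W.
\end{equation}
\end{lemma}

\begin{proof}
In the course of the proof we \emph{exclude} a bounded number of non-zero Laurent polynomials of bounded degree, which depend only on $\Phi$ and $\Psi$. We take $P$ to be the product of all their $W$-translates.

Multiplying the two equations in \eqref{eqn:two} shows that at the point $\gamma_1$, the vector $(b,b',bb'-1)$ solves the linear system
\begin{equation}\label{eqn:linear}
x_1\Psi^w+x_2\Phi^w+x_3=-\Phi^w\Psi^w\qquad(w\in W).
\end{equation}
Since $\gamma_2$ is generic, there are $w_1,w_2,w_3$ for which the numbers $z_i=\gamma_2^{w_i\lambda}$ are distinct. At $\gamma_1$, the determinant of the corresponding three equations equals that of the matrix with rows $(z_i^{-1},z_i,1)$, which is not zero. Solving these three equations by Cramer's rule over $\CC(\bT)$, we obtain rational functions $\beta=x_1$ and $\beta'=x_2$ of bounded degree, with $\beta(\gamma_1)=b$ and $\beta'(\gamma_1)=b'$. They depend only on $\Phi$, $\Psi$ and the triple $(w_1,w_2,w_3)$, for which there are boundedly many choices.

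Since $\sum_ww\lambda=0$, the equations
\begin{equation}\label{eqn:identities}
(\beta+\Phi^w)(\beta'+\Psi^w)=1\quad(w\in W),\qquad\prod_{w\in W}(\beta+\Phi^w)=1
\end{equation}
hold at $\gamma_1$. If one of them is not an identity, we exclude the polynomial obtained from it by clearing the determinant from the denominator. We may thus assume that all of them hold in $\CC(\bT)$.

Then $(\beta,\beta',\beta\beta'-1)$ solves the whole system \eqref{eqn:linear} over $\CC(\bT)$. This system has rank three and is permuted by $W$, so $\beta$ is $W$-invariant. The last equation in \eqref{eqn:identities} shows that $\beta$ is integral over $\CC[\bT]$, hence lies in $\CC[\bT]$, and then that $\beta+\Phi$ is a unit. So $\beta+\Phi=\zeta e^\nu$ for a constant $\zeta$ and a bounded weight $\nu$. By invariance, $\beta+\Phi^w=\zeta e^{w\nu}$, and taking the product over $w$ gives $\zeta^{|W|}=1$. Thus
\[
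\gamma_2^{w\lambda}=\zeta\,\gamma_1^{w\nu}\qquad\text{for all }w\in W.
\]

Finally, exclude the polynomials $e^{w\nu}-e^\nu$ with $w\nu\neq\nu$. If $w\lambda=\lambda$, then $\gamma_1^{w\nu}=\gamma_1^\nu$, and so $w\nu=\nu$. The fundamental weight $\lambda$ is fixed by all the simple reflections but one, and hence $\nu\in\ZZ\lambda$.
\end{proof}

\begin{lemma}\label{lem:same}
If \eqref{eqn:power} holds, then $Y_2=\pm Y_1$.
\end{lemma}

\begin{proof}
The orbit $W\lambda$ spans the weights of one absolutely simple factor over $\QQ$. So by \eqref{eqn:power}, the component of $\gamma_2\gamma_1^{-j}$ in this factor has finite order. Since $\bG^\ad(\QQ)$ projects injectively to the corresponding factor of $\bG^\ad$, the element $\gamma_2\gamma_1^{-j}$ has finite order. Definition \ref{def:element} then gives $Y_2=jY_1$. By (b), both norms lie in $[(1-\eta)T,T]$, so $j=\pm1$.
\end{proof}

\subsection{One short period: proof of Theorem \ref{thm:unique}}

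By \eqref{eqn:multiplicity}, it is enough to bound the total volume of the tori with $N_T(F)>2$. Those with a regular period of norm at most $T$ that is not good are covered by Lemma \ref{lem:good}. Each of the others has good periods $Y_1$ and $Y_2\neq\pm Y_1$. For these, \eqref{eqn:power} fails by Lemma \ref{lem:same}. By Lemma \ref{lem:negligible}, it suffices to show that the number of possible values of $\chi(\gamma_1)$ is $\lesssim e^{(\delta/2-c)T}$, with $c$ independent of $\sigma$. We then take $\sigma$ small.

Suppose first that $|W\lambda|\geq3$. By Lemmas \ref{lem:few} and \ref{lem:eliminate}, the point $\chi(\gamma_1)$ lies on one of $\lesssim1$ hypersurfaces of bounded degree. It also lies in the box $B$ from the proof of Lemma \ref{lem:good}, and $\vol B\lesssim e^{\delta T/2}$. Lemma \ref{lem:box}(i) with $\eps=0$ gives the required bound.

Suppose now that $|W\lambda|=2$, so that $\bG$ is a form of $\SL_2^r$. Then \eqref{eqn:expand} reads
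\[
\gamma_2^{\pm\lambda}=b+y\,\gamma_1^{\mp\lambda},
\]
where $y\neq0$ because $\gamma_2$ is regular. Here $y=b_v$ with $\lambda_v=\lambda$. So by \eqref{eqn:conjugates} and Lemma \ref{lem:integral}, all conjugates of $y$ are $\lesssim1$, its denominator is $\lesssim1$, and there are $\lesssim1$ possibilities for it. The traces $x_i=\gamma_i^\lambda+\gamma_i^{-\lambda}$ lie in $E$, have bounded denominators, and have all conjugates at most $e^{CT}$. They satisfy $x_2^2-4=y^2(x_1^2-4)$. If $y^2=1$, then $x_2=\pm x_1$ and \eqref{eqn:power} holds. Hence
\[
(x_2+yx_1)(x_2-yx_1)=4(1-y^2)\neq0.
\]

Fix $y$ and clear denominators. The first factor becomes a divisor of a fixed non-zero integer of $E$ whose norm is $\lesssim1$. There are $\lesssim1$ choices for the ideal it generates. By Dirichlet's unit theorem, each of these ideals has at most $CT^{[E:\QQ]}$ generators with all conjugates at most $e^{CT}$. The first factor determines the second, and hence $x_1$. Finally $x_1$ determines $\chi(\gamma_1)$, because the Galois group permutes the forms $\ell_j$ transitively up to roots of unity. So $\chi(\gamma_1)$ takes $\lesssim T^{[E:\QQ]}$ values, which is more than enough. \qed

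\subsection{Proofs of Theorem \ref{thm:equi} and Corollary \ref{cor:class}}

Each $w\in W_\fa$ acts on $\Gamma\backslash G/M$ by a bi-Lipschitz map that preserves $\mu$. It carries periodic tori to periodic tori, preserves their measures, and acts on their periods by the corresponding isometry of $\fa$. Hence
\[
\sum_FN_T(F)\int_F\ph=\sum_{w\in W_\fa}\sum_FN_T^+(F)\int_F\ph\circ w.
\]
By Theorem \ref{thm:unique}, the left-hand side differs from $2\sum_{\sys F\leq T}\int_F\ph$ by $O(e^{(\delta-u)T}\sup|\ph|)$. Applying Theorem \ref{thm:DL} to the right-hand side proves Theorem \ref{thm:equi}.

For the corollary, take $\Gamma=\SL_n(\ZZ)$ and identify $\Gamma\backslash G$ with the space of unimodular lattices in $\RR^n$. The $A$-orbit of a lattice is compact exactly when the diagonal matrices preserving it form an order $\OOO\subset\RR^n$ in a totally real field of degree $n$; see \cite{ELMV09}. Each isomorphism class of orders occurs as $n!/|\Aut\OOO|$ subrings of $\RR^n$.

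The unimodular lattices belonging to a given subring form $h(\OOO)$ orbits of $A\times\{\pm1\}^n$, each with stabilizer $\OOO^\times$. Modulo $M$, such an orbit is the quotient of $\fa\times\{\pm1\}$ by the image of $\OOO^\times$ under the map that sends a unit $\theta$ to $\Log\theta$ and its norm. This quotient consists of one or two periodic tori, whose periods are the vectors $\Log\theta$ with $\theta$ of norm one. Its Euclidean volume is $2\sqrt nR(\OOO)$ for even $n$ and $\sqrt nR(\OOO)$ for odd $n$.

The Euclidean norm on $\fa$ is a constant multiple of the Killing norm, and for the Euclidean norm we have $\delta=\sqrt{n(n^2-1)/3}$. The corollary is now the case $\ph=1$ of Theorem \ref{thm:equi}. \qed

\end{document}
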